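\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Ha}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{ttt}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title{Morse--Sard theorem and moduli of continuity: the exact smoothness condition for classical and Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the following problem: {\sl exactly how smooth must a mapping $v:\R^n\to\R^d$, $n>d$, be for its critical values to have measure zero?} It is known that a Lipschitz or Zygmund condition on $\nabla^{n-d}v$ is enough, and that no H\"older condition of exponent less than one is.

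We give a necessary and sufficient condition. The Morse--Sard theorem holds for all mappings whose derivatives of order $n-d$ have modulus of continuity $\omega$ if and only if
$$\int_0^1\Bigl(\frac{t}{\omega(t)}\Bigr)^{\frac1{n-d+1}}\frac{dt}t=\infty .$$
Criteria of the same kind are obtained for the theorems of Federer and Dubovitski\u{\i}, in every rank, and for smoothness measured in $L_p$ throughout the range $p>1$, $sp>n$, where $s$ is the order of smoothness. Although $s$ does not depend on $p$, the exact condition does: one may lose the factor $\log^{s-1/p}(1/t)$, and no higher power of the logarithm.

We also find the exact modulus for Whitney's critical arcs and for uniqueness in the planar autonomous continuity equation. The proofs rest on a new estimate of critical values on cubes, in which all scales contribute at once.
\end{abstract}

\section{Introduction}

Let $n>d$. By the theorem of Morse \cite{Mo} and Sard \cite{S}, the critical values of a mapping $v\in C^{n-d+1}(\R^n,\R^d)$ form a set of Lebesgue measure zero. Examples going back to Whitney \cite{Wh} show that this fails in $C^{n-d,\alpha}$ for every $\alpha<1$. On the other side, Bates \cite{Ba} proved the theorem for $C^{n-d,1}$, and Norton \cite{N2} proved it when $\nabla^{n-d}v$ lies in the Zygmund class. The purpose of this paper is to locate the threshold exactly.

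We first fix some notation. For a $C^1$ mapping $v$ put
$$Z_{v,m}=\{x\in\R^n:\rank\nabla v(x)\le m\}.$$
A {\it modulus of continuity} is a continuous concave function $\omega:[0,\infty)\to[0,\infty)$ that vanishes at $0$ and nowhere else. We write $v\in C^{k,\omega}$ if $v\in C^k$ and $|\nabla^kv(x)-\nabla^kv(y)|\le C\omega(|x-y|)$ for all $x,y$. The symbol $\Ha^q$ stands for Hausdorff measure.

\begin{ttt}\label{T1}
Let $m\ge0$ and $k\ge1$ be integers, $m<q\le d$, $q<n$, and $s=\frac{n-m}{q-m}$. Let $\omega$ be any modulus of continuity. The equality $\Ha^q(v(Z_{v,m}))=0$ holds for every $v\in C^{k,\omega}(\R^n,\R^d)$ if and only if
\begin{equation}\label{crit}
\int_0^1\frac{dt}{\bigl(t^k\omega(t)\bigr)^{1/s}}=\infty .
\end{equation}
\end{ttt}

For $\omega(t)=t^\alpha$, condition (\ref{crit}) reads $k+\alpha\ge s$, and we recover Moreira's theorem \cite{Mor}. The classical Morse--Sard theorem is the case $q=d$, $m=d-1$, $s=n-d+1$. Thus it holds in $C^{n-d,\omega}$, with $\omega(t)=t\log^\beta(1/t)$ near $0$, precisely when $\beta\le n-d+1$. For comparison, Zygmund functions have this modulus with $\beta=1$.

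The same condition governs the phenomenon discovered by Whitney.

\begin{cor}\label{C1}
Let $n\ge2$. There is a function $f\in C^{n-1,\omega}(\R^n)$ that is nonconstant on a connected set of critical points if and only if
$$\int_0^1\Bigl(\frac t{\omega(t)}\Bigr)^{1/n}\,\frac{dt}t<\infty.$$
\end{cor}

Together with the work of Alberti, Bianchini and Crippa \cite{ABC}, this determines the exact modulus in a uniqueness problem.

\begin{cor}\label{C2}
The following are equivalent:
\begin{itemize}
\item[(i)] for every compactly supported divergence-free field $b:\R^2\to\R^2$ with $|b(x)-b(y)|\le C\omega(|x-y|)$, bounded weak solutions of $\partial_tu+{\rm div}(bu)=0$ are determined by their initial data;
\item[(ii)] $\displaystyle\int_0^1\frac{dt}{\sqrt{t\,\omega(t)}}=\infty$.
\end{itemize}
\end{cor}

Condition (ii) admits $\omega(t)=t\log^2(1/t)$, so it is strictly weaker than the Osgood condition $\int_0^1dt/\omega(t)=\infty$.

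\subsection{The exact condition for the case of Sobolev type spaces}

Let $L:(0,1]\to(0,\infty)$ be continuous and {\it slowly varying}, that is, $L(\lambda t)/L(t)\to1$ as $t\to0$ for every $\lambda>0$. Fix an integer $N>s$, and let $\Delta^N_h$ be the difference of order $N$ with step $h$. The Sobolev--Nikol'ski\u{\i} space $H^{s,L}_p$ consists of all $v\in L_p$ such that
$$\|\Delta_h^Nv\|_{L_p}\le C|h|^sL(|h|)\qquad\mbox{for }0<|h|\le1 .$$
For $L\equiv1$ this is the Besov space $B^s_{p,\infty}$, which contains the Sobolev and Bessel potential spaces $W^s_p$ and $\mathscr L^s_p$.

If $sp>n$, these mappings are continuous, but they need not be differentiable everywhere. Let $A_v$ be the set of points at which $v$ is not differentiable or which are not Lebesgue points of $\nabla v$. Following \cite{FKR2}, we count all of them as critical:
$$Z_{v,m}=A_v\cup\{x\notin A_v:\rank\nabla v(x)\le m\}.$$

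\begin{ttt}\label{T2}
Let $m,q,s$ be as in Theorem \ref{T1}, let $1<p\le\infty$ and $sp>n$, and let $L$ be slowly varying. The equality $\Ha^q(v(Z_{v,m}))=0$ holds for every $v\in H^{s,L}_p(\R^n,\R^d)$ if and only if
\begin{equation}\label{critp}
\int_0^1L(t)^{-\frac1{s-1/p}}\,\frac{dt}t=\infty .
\end{equation}
\end{ttt}

Some comments are in order.
\begin{itemize}
\item For $L(t)=\log^\beta(e/t)$ the criterion is $\beta\le s-1/p$. The order of smoothness $s$ is the same for all $p$, but the exact threshold is not. The classical threshold is its limit as $p\to\infty$.
\item The case $p=\infty$, $L\equiv1$, $q=d$ is Norton's theorem \cite{N2}.
\item When (\ref{critp}) fails, the counterexample is of class $C^1$. So the set $A_v$ plays no part in the necessity.
\item We do not treat the limiting cases $p=1$ and $sp=n$.
\end{itemize}

\subsection{Remarks on earlier work}

For $C^k$ mappings the equality $\Ha^{m+(n-m)/k}(v(Z_{v,m}))=0$ is due to Dubovitski\u{\i} and Federer, see \cite[3.4.3]{Fed}. Its H\"older version was conjectured by Norton \cite{N1} and proved by Moreira \cite{Mor}, after partial results of Yomdin \cite{Yom} and Bates \cite{Ba}. The Sobolev theory began with De Pascale \cite{DeP}. It was carried to minimal integrability by Bourgain, Korobkov and Kristensen \cite{BKK,KK} and by Haj\l asz, Korobkov and Kristensen \cite{HKK}, and to fractional orders by Ferone, Korobkov and Roviello \cite{FKR1}. See \cite{AFG} for related pointwise conditions. To our knowledge, no necessary and sufficient condition on the modulus of continuity was known before.

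Our starting point is the paper \cite{FKR2} of Ferone, Korobkov and Roviello, which estimates the images of $\tau$-dimensional subsets of the critical set. Their theorem shows that, near the threshold, critical sets of dimension less than $n$ are harmless. What remains is to understand critical sets that almost fill space.

The mechanism is the following. In order to spread the critical values at the scale $2^{-j}$, a mapping must separate large parts of the critical set by corridors free of critical points. Its smoothness forces these corridors to occupy a definite fraction $b_j$ of the volume. There is room for all of them only if $\sum b_j<\infty$.

Several ingredients come from earlier work. We use Yomdin's entropy estimate \cite{Yom} and the set function of \cite{HKK}. The observation that a mapping is flatter where its critical points are dense underlies the endpoint results of \cite{Ba,Mor}; we make it quantitative. The packing of porous cubes and the averaging over lattice paths are standard devices. Divergence conditions of a similar kind occur in \cite{JM,KR}. Our examples follow Whitney's scheme, on a Cantor set of positive measure; for planar examples of this type see \cite{ABC,DG}.

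\subsection{The exact condition for Dubovitski\u{\i}--Fubini type properties}

Dubovitski\u{\i} \cite{Du} showed that, even when the Morse--Sard theorem fails, almost every level set meets the critical set in a small set. In \cite{HKK,FKR1,FKR2} this was developed into a family of statements with two parameters. We can determine the threshold for each of them.

From now on we fix an integer $m\ge0$ and real numbers $q,\mu$ with
\begin{equation}\label{par}
m<q\le d,\qquad\mu\ge0,\qquad q+\mu<n,\qquad\mbox{and put}\quad s=\frac{n-m-\mu}{q-m}>1 .
\end{equation}
Call a set $E\subset\R^n$ {\it negligible} for $v$ if
$$\Ha^\mu\bigl(E\cap v^{-1}(y)\bigr)=0\qquad\mbox{for $\Ha^q$-almost all }y\in\R^d .$$
Here $\Ha^\beta$ is the counting measure for $\beta\le0$. A countable union of negligible sets is negligible.

\begin{ttt}[Smooth case]\label{T3}
Assume (\ref{par}), let $k\ge1$, and let $\omega$ be any modulus of continuity. The set $Z_{v,m}$ is negligible for every $v\in C^{k,\omega}(\R^n,\R^d)$ if and only if (\ref{crit}) holds.
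\end{ttt}

\begin{ttt}[Sobolev case]\label{T4}
Assume (\ref{par}), let $1<p\le\infty$ and $sp>n$, and let $L$ be slowly varying. The set $Z_{v,m}$ is negligible for every $v\in H^{s,L}_p(\R^n,\R^d)$ if and only if (\ref{critp}) holds.
\end{ttt}

For $\mu=0$, a set $E$ is negligible exactly when $\Ha^q(v(E))=0$. So Theorems \ref{T1}--\ref{T2} are special cases of Theorems \ref{T3}--\ref{T4}.

\section{Preliminaries}

Put $a=q-m$, so that
\begin{equation}\label{nsum}
n=m+\mu+sa .
\end{equation}
Points of $\R^n$ and of $\R^d$ are written as $x=(x',x'')$ with $x'\in\R^m$, and $\nabla''$ is the gradient in $x''$. Cubes have sides parallel to the axes, and dyadic cubes are half-open. We denote by $Q(x,r)$ the closed cube with centre $x$ and side $2r$, by $\lambda Q$ the concentric dilate of $Q$, and by $|E|$ the Lebesgue measure of $E$.

For a polynomial $P$ of bounded degree and a cube $Q$ of side $r$, equivalence of norms gives
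\begin{equation}\label{markov}
r\sup_Q|\nabla P|+\sup_{\lambda Q}|P|\le C\sup_Q|P|\le\frac{C'}{|Q|}\int_Q|P|
\end{equation}
for each fixed $\lambda$.

If $L$ is slowly varying, then for every $\delta>0$ the function $t^\delta L(t)$ is increasing and $t^{-\delta}L(t)$ is decreasing, up to constant factors. Also, $tL(t)$ is asymptotically equivalent at $0$ to a continuous strictly increasing function. See \cite[\S1.5]{BGT}.

\subsection{On a Fubini type theorem}

For a mapping $v$ defined on a set $E\subset\R^n$ put
$$\Phi_v(E)=\inf\sum_l(\diam D_l)^\mu\bigl(\diam v(D_l)\bigr)^q ,$$
where the infimum is over countable covers of $E$ by bounded sets $D_l\subset E$, and $0^0=1$. This set function is countably subadditive. A bi-Lipschitz change of variables on $E$ changes it by a bounded factor. For continuous $v$, the sets $D_l$ can be replaced by their closures, and the next result applies.

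\begin{ttt}[{\cite[Theorem 5.3]{HKK}}]\label{Fub}
If $v:\R^n\to\R^d$ is continuous and $\Phi_v(E)=0$, then $E$ is negligible.
\end{ttt}

\subsection{On near-critical values of polynomials}

\begin{ttt}[\cite{Yom}, see also \cite{FKR1}]\label{Yom}
Let $P:\R^n\to\R^d$ be a polynomial of degree at most $N$, let $Q$ be a cube of side $r$, and let $0<\e\le1$, $B\ge1$. Consider the points of $Q$ where $|\nabla P|\le B$ and the $(m+1)$-st largest singular value of $\nabla P$ is at most $B\e$. Their image under $P$ can be covered by $C\e^{-m}$ balls of radius $\e r$, with $C=C(n,d,m,N,B)$.
\end{ttt}

\subsection{On mappings of Sobolev type}

\begin{ttt}[{\cite[Theorems 1.2 and 1.7]{FKR2}}]\label{FKR}
Let $0\le m<n$, $r\ge1$, $1<p<\infty$, $rp>n$ and $v\in\mathscr L^r_p(\R^n,\R^d)$. Suppose that
$$\max\{m,\,n-(r-1)p\}<\tau\le n,\qquad q>m .$$
Then $\Ha^\tau(A_v)=0$. If $E\subset Z_{v,m}$ and $\Ha^\tau(E)<\infty$, then $\Ha^{\mu'}(E\cap v^{-1}(y))=0$ for $\Ha^q$-almost all $y$, where
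$$\mu'=\tau-m-\Bigl(r-\frac{n-\tau}p\Bigr)(q-m).$$
\end{ttt}

For the rest of this subsection, let $v\in H^{s,L}_p$ with $1<p\le\infty$ and $sp>n$. Then $v$ is bounded and continuous. Note that $p>a$, because $sa\le n$.

\begin{lem}\label{negl}
Every subset of $Z_{v,m}$ of Hausdorff dimension less than $n$ is negligible. So are $A_v$ and, when $m\ge1$, the set $Z_{v,m-1}$.
\end{lem}

\begin{proof}
For $p<\infty$ we have $v\in\mathscr L^r_p$ for all $r<s$. For $p=\infty$ the same is true for every finite exponent after multiplication by a cutoff function. So we may apply Theorem \ref{FKR}.

By (\ref{nsum}),
$$\mu'=\mu-(n-\tau)(1-a/p)+(s-r)a.$$
Choose $\tau<n$ close to $n$, and then $r$ close to $s$. This gives $\mu'<\mu$ and proves the claims about sets of dimension less than $n$ and about $A_v$.

With $m-1$ in place of $m$ and with $\tau=n$, the exponent is $\mu'=\mu+1-r+(s-r)a$. It is again less than $\mu$ for $r$ close to $s$.
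\end{proof}

For a dyadic cube $Q$ put
$$e(Q)=\min_{\deg P<N}\ \sup_{3Q}|v-P| .$$
Write $e_j(x)=e(Q)$, where $Q$ is the dyadic cube of side $2^{-j}$ containing $x$. Note that $3Q\supset Q(x,2^{-j})$ up to its boundary. Put $L_j=L(2^{-j})$.

\begin{lem}\label{budget}
For $j\ge0$ we have $\|e_j\|_{L_p}\le C2^{-js}L_j$.
\end{lem}

\begin{proof}
Let $P_Q$ be a best $L_p$ approximation of $v$ on $5Q$ of degree less than $N$, and put $f(Q)=|Q|^{-1/p}\|v-P_Q\|_{L_p(5Q)}$. By the Whitney--Brudny\u{\i} inequality (see \cite{DVP}), the sum over dyadic cubes of side $2^{-l}$ satisfies
$$\Bigl(\sum|Q|f(Q)^p\Bigr)^{1/p}\le C\sup_{|h|\le2^{-l}}\|\Delta^N_hv\|_{L_p}\le C2^{-ls}L_l .$$
Let $Q$ have side $2^{-j}$ and let $y\in3Q$. Compare $P_Q$ successively with the polynomials of the dyadic cubes containing $y$. By (\ref{markov}),
$$e(Q)\le C\sum_{l\ge j}\max\{f(Q'):Q'\subset3Q\mbox{ dyadic of side }2^{-l}\}.$$
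Bound each maximum by an $\ell_p$ sum. Minkowski's inequality gives
$$\|e_j\|_{L_p}\le C\sum_{l\ge j}2^{(l-j)n/p}\,2^{-ls}L_l\le C2^{-js}L_j,$$
because $s>n/p$.
\end{proof}

\section{Estimates on cubes involving all scales}

To a sequence of approximation errors $t_j>0$ we associate
\begin{equation}\label{eb}
\e_j=2^jt_j,\qquad b_j=2^{-j}\,t_j^{-1/s}.
\end{equation}

\subsection{Estimates on cubes for mappings in normal form}

The next theorem is the heart of the paper. It makes no regularity assumption on $G$ other than (\ref{hyp}).

\begin{ttt}\label{main}
Let $v(x)=(x',G(x))$, where $G$ takes values in $\R^{d-m}$. Let $E\subset\R^n$, $i\in\N$ and $B\ge1$. Suppose that $\e_j\to0$ and
$$\e_j/B\le\e_{j+1}\le\e_j\le1\qquad\mbox{for }j\ge i.$$
Suppose also that for all $x\in E$ and $j\ge i$ there is a polynomial $P=P_{x,j}$ of degree at most $N$ such that
\begin{equation}\label{hyp}
|G-P|\le t_j\ \mbox{ and }\ |\nabla P|\le B\ \mbox{ on }Q(x,2^{-j}),\qquad|\nabla''P(x)|\le\e_j .
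\end{equation}
Then for every cube $Q$ of side $2^{-i}$,
\begin{equation}\label{mainest}
\Phi_v(E\cap Q)\le C\,|Q|\,\Bigl(\sum_{j\ge i}b_j\Bigr)^{-sa},
\end{equation}
where $C$ depends only on $n,d,m,q,\mu,N,B$. In particular, $\Phi_v(E\cap Q)=0$ if the series diverges.
\end{ttt}

\begin{proof}
Let $K\ge16$ be a power of two, to be chosen in Step 3 in terms of $n$ and $N$. Put $r_j=2^{-j}/K$, and let $\D_j$ be the family of dyadic cubes of side $r_j$. It is enough to prove (\ref{mainest}) with a cube $R\in\D_i$ in place of $Q$. We may assume $E\subset R$.

For $S\in\D_j$ put $S^*=(K/4+1)S$. This is a union of cubes of $\D_j$. We call $S$
\begin{itemize}
\item {\it occupied} if it meets $E$, and {\it empty} otherwise;
\item {\it full} if all cubes of $\D_j$ in $S^*$ are occupied;
\item {\it porous} if $S^*$ contains both occupied and empty cubes of $\D_j$.
\end{itemize}
For each occupied $S\in\D_j$, choose $x\in S\cap E$ and put $P_S=P_{x,j}$. Then $S^*\subset Q(x,2^{-j-1})$. If $y\in E\cap S^*$, then $|P_S-P_{y,j}|\le2t_j$ on $Q(y,2^{-j-1})$. By (\ref{markov}) and (\ref{hyp}),
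\begin{equation}\label{near}
|\nabla''P_S|\le C\e_j\qquad\mbox{on }E\cap S^* .
\end{equation}

{\it Step 1. One scale.}
Apply Theorem \ref{Yom} to $(x',P_S(x))$. By (\ref{near}), the set $v(E\cap S)$ is covered by $C\e_j^{-m}$ balls of radius $Ct_j$. Using (\ref{nsum}) and (\ref{eb}), we obtain
$$\Phi_v(E\cap S)\le Cr_j^\mu\e_j^{-m}t_j^q\le Cb_j^{-sa}|S| .$$
Summing over the cubes $S\subset R$ gives
\begin{equation}\label{one}
\Phi_v(E)\le C_1b_j^{-sa}|R|\qquad\mbox{for every }j\ge i .
\end{equation}

{\it Step 2. Porous cubes are few.}
Let $\pi_j$ be the total volume of the porous cubes of $\D_j$. If $S\in\D_j$ is porous, then $S^*$ contains a segment from a point of $E$ to the centre of an empty cube. Some point $z$ of this segment has $\dist(z,E)=r_j/2$. The ball $B(z,r_j/8)$ lies in
$$Y_j=\{y:r_j/3<\dist(y,E)<2r_j/3\}.$$
The balls coming from different cubes of $\D_j$ have bounded overlap, so $\pi_j\le C|Y_j|$. The sets $Y_j$, $j\ge i$, are disjoint subsets of $3R$. Hence
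\begin{equation}\label{pack}
\sum_{j\ge i}\pi_j\le C|R| .
\end{equation}

For a full cube $S\in\D_j$, let $\mathcal W(S)$ be the family of its maximal dyadic subcubes that are not full. Denote by $l(W)>j$ the generation of such a cube $W$. The parent of $W$ is full, hence occupied, and it lies in $W^*$. Therefore $W$ is porous. Define the weight of a full cube by
$$u(S)=\sum_{W\in\mathcal W(S)}\frac{\e_{l(W)-1}}{\e_j}\,\frac{|W|}{|S|}.$$
Put $u(S)=1$ for porous cubes, and $u(S)=0$ for all remaining cubes. Then
$$w_j:=\sum_{S\in\D_j}u(S)|S|\le\pi_j+\sum_{l>j}\frac{\e_{l-1}}{\e_j}\,\pi_l .$$
Let $\sigma=2^{(1-s)/2}<1$ and $\J=\{j\ge i:\e_{j+1}\le\sigma\e_j\}$. Since $\e_j$ is nonincreasing, for every $l$ we have $\sum_{j\in\J,\,j\le l}\e_l/\e_j\le(1-\sigma)^{-1}$. So (\ref{pack}) yields
\begin{equation}\label{packw}
\sum_{j\in\J}w_j\le C_2|R| .
\end{equation}

{\it Step 3. Chains of full cubes.}
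Let $S\in\D_j$ be full. Every point of $S^*$ is within $\sqrt n\,r_j$ of $E\cap S^*$. Apply (\ref{markov}) to any entry $\Pi$ of $\nabla''P_S$. With (\ref{near}), this gives
$$\sup_{S^*}|\Pi|\le C\e_j+\frac{C(n,N)}K\sup_{S^*}|\Pi| .$$
We fix $K\ge2C(n,N)$. Then $|\nabla''P_S|\le C\e_j$ on $S^*$, and consequently
\begin{equation}\label{flat}
|G(y)-G(z)|\le Ct_j\qquad\mbox{whenever }y,z\in S^*,\ y'=z' .
\end{equation}

Now let $S$ and $\tilde S=S+h$ be full cubes of $\D_j$ with a common face, where $h'=0$. We claim that for $y\in S$
\begin{equation}\label{line}
|G(y+h)-G(y)|\le C\sum t_{l(W)-1},
\end{equation}
where the sum is over the cubes $W\in\mathcal W(S)\cup\mathcal W(\tilde S)$ that meet the segment $[y,y+h]$.

Indeed, for $l>j$ the set $S\cup\tilde S$ is partitioned into the cubes $W$ with $l(W)\le l$ and some full cubes of $\D_l$. They cut the segment into finitely many intervals. On an interval lying in a cube $W$, apply (\ref{flat}) to the parent of $W$. There are at most $2^{l-j}+1$ other intervals. By (\ref{flat}) they contribute at most $C2^{l-j}t_l=C2^{-j}\e_l$ in total. Letting $l\to\infty$ proves (\ref{line}).

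The points $y\in S$ whose segment meets a given cube $W$ form a set of measure at most $r_jr_{l(W)}^{n-1}$. So the mean over $S$ of the right side of (\ref{line}) is at most $Ct_j(u(S)+u(\tilde S))$.

Next, consider a chain of distinct full cubes of $\D_j$ from $S$ to $S_0=S+h$, in which consecutive cubes are adjacent in an $x''$ direction. Suppose that the weights of its cubes add up to less than $1$. Adding the inequalities (\ref{line}) along the chain, we see that the polynomial $P_{S_0}(y+h)-P_S(y)$ has mean absolute value at most $Ct_j$ on $S$. By (\ref{markov}) it is bounded by $Ct_j$ on all of $S$. Let $z$ be the centre of $S_0$. Since $|\nabla''P_{S_0}|\le C\e_j$ on $S_0$, we conclude that
\begin{equation}\label{sheet}
|G(y)-P_{S_0}(y',z'')|\le Ct_j\qquad\mbox{for all }y\in S .
\end{equation}

{\it Step 4. Removing most of the volume.}
Let $j>i$, and let $M\le2^{j-i}$ be a power of two. We show that there is a union $V\subset R$ of cubes of $\D_j$ such that
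\begin{equation}\label{most}
|V|\le nMw_j,\qquad\Phi_v(E\setminus V)\le C_3(Mb_j)^{-sa}|R| .
\end{equation}

Divide $R$ into columns $I\times Q''$, where $I\subset\R^m$ is a dyadic cube of side $r_j$ and $Q''\subset\R^{n-m}$ is a dyadic cube of side $Mr_j$. The cubes of $\D_j$ in one column form a grid $\{1,\dots,M\}^{n-m}$. Let $U$ be the sum of their weights.

Join two cubes $S,S_0$ of this grid by the path that adjusts the coordinates one after another. This path lies on $n-m$ grid lines. If $S$ and $S_0$ are independent and uniformly distributed, each of these lines is uniformly distributed among the $M^{n-m-1}$ lines of its direction. So the mean weight of the path is at most $nM^{m+1-n}U$. Fix $S_0$ for which the mean over $S$ obeys this bound. Then the path has weight at least $1$ for at most $nMU$ cubes $S$. Let $V$ be the union of these cubes over all columns. This gives the first inequality in (\ref{most}).

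Let $S$ be an occupied cube of the column that is not in $V$. Its path contains no porous cube. An occupied cube that is not porous is full, and the neighbours of a full cube are occupied. Hence the whole path consists of full cubes, and (\ref{sheet}) holds.

The function $P_{S_0}(\cdot,z'')$ is $B$-Lipschitz on $I$. Divide $I$ into at most $C\e_j^{-m}$ cubes of side at most $t_j$. This splits the part of $E\setminus V$ in the column into $C\e_j^{-m}$ sets of diameter at most $CMr_j$, whose images have diameter at most $Ct_j$. By (\ref{nsum}) and (\ref{eb}), their total contribution is at most
$$C(Mr_j)^\mu\e_j^{-m}t_j^q\le C(Mb_j)^{-sa}\,r_j^m(Mr_j)^{n-m}.$$
The last factor $r_j^m(Mr_j)^{n-m}$ is the volume of the column. Summing over the columns proves (\ref{most}).

{\it Step 5. Induction on scales.}
Fix a large integer $J$ and put
$$T_j=\sum\{b_l:l\in\J,\ j\le l\le J\}.$$
We prove by descending induction on $i$ that
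\begin{equation}\label{ind}
\Phi_v(E\cap R)\le C_*T_i^{-sa}|R|\qquad\mbox{for all }R\in\D_i .
\end{equation}
This is legitimate because the hypotheses for $i$ imply those for all larger indices, and they pass to subsets of $E$. The inequality is trivial when $T_i=0$, in particular for $i>J$. So let $T=T_i>0$, and again assume $E\subset R$. Choose
$$0<\eta\le\tfrac1{16}\quad\mbox{with}\quad8n\,2^{sa}C_2\,\eta\le\tfrac12,\qquad\mbox{and put}\quad C_*=2(C_1+C_3)\eta^{-sa}.$$

If $b_j\ge\eta T$ for some $j\ge i$, then (\ref{one}) gives (\ref{ind}). Otherwise, for each $j\ge i$ let $M_j\ge2$ be the power of two with $\eta T\le M_jb_j<2\eta T$. Let $\J'$ be the set of indices $j\in\J$ such that $T_j\ge T/2$ and $M_j\le2^{j-i}$.

The indices $j\in\J$ with $T_j\ge T/2$ contribute at least $T/2$ to the sum $T$. The indices with $M_j>2^{j-i}$ have $b_j<2\eta T2^{i-j}$, so they contribute at most $4\eta T\le T/4$. Therefore
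$$\sum_{j\in\J'}\frac1{M_j}\ge\frac1{2\eta T}\sum_{j\in\J'}b_j\ge\frac1{8\eta}.$$
By (\ref{packw}), some $j\in\J'$ satisfies $M_jw_j\le8\eta C_2|R|$. Also $j>i$, because $M_j\ge2$. Apply (\ref{most}) with $M=M_j$, and apply the induction hypothesis to the cubes of $V$. We obtain
$$\Phi_v(E)\le C_3(\eta T)^{-sa}|R|+C_*(T/2)^{-sa}\,8n\eta C_2|R|\le C_*T^{-sa}|R| .$$
This proves (\ref{ind}).

It remains to restore the indices outside $\J$. We have $b_{j+1}/b_j=\frac12(2\e_j/\e_{j+1})^{1/s}$. This ratio is always bounded, and for $j\notin\J$ it is at most $\sigma^{1/s}<1$. Hence
$$\sum_{j=i}^Jb_j\le b_i+\sigma^{1/s}\sum_{j=i}^Jb_j+CT_i,\qquad\mbox{so that}\qquad\sum_{j=i}^Jb_j\le C(b_i+T_i).$$
Combine (\ref{one}) for $j=i$ with (\ref{ind}), and let $J\to\infty$. This gives (\ref{mainest}).
\end{proof}

\subsection{Estimates on cubes for Sobolev type classes}

Let $v\in H^{s,L}_p$ be as in Theorem \ref{T4}. Fix $\gamma\in(0,1)$ with $1+\gamma<s$.

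Call a bounded set $E\subset Z_{v,m}\setminus A_v$ {\it regular} if it has the following two properties:
\begin{itemize}
\item there is $i_0$ such that $e_j(x)\le2^{-j(1+\gamma)}$ for all $x\in E$ and $j\ge i_0$;
\item some fixed $m\times m$ minor of $\nabla v$ is bounded away from zero on $E$ (this condition is void for $m=0$).
\end{itemize}
Call a sequence $(t_j)_{j\ge i}$ {\it admissible} if
$$2^{-j(s+1)}\le t_j\le2^{-j(1+\gamma)}\qquad\mbox{and}\qquad2^{-s-1}\le t_{j+1}/t_j\le2^{-1-\gamma}.$$

\begin{ttt}\label{sobcube}
For every regular set $E$ there are constants $i_1$ and $C$ with the following property. Let $i\ge i_1$, let $(t_j)_{j\ge i}$ be admissible, and let $Q$ be a cube of side $2^{-i}$. Then the set
$$E'=\{x\in E\cap Q:e_j(x)\le t_j\mbox{ for all }j\ge i\}$$
satisfies $\Phi_v(E')\le C|Q|\bigl(\sum_{j\ge i}b_j\bigr)^{-sa}$.
\end{ttt}

\begin{proof}
We bring $v$ to normal form near $E'$. All constants below may depend on $v$ and $E$, but not on $i$, $Q$ or $(t_j)$. After permuting coordinates, we may assume that the chosen minor is the leading one.

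For $x\in E$, let $P_j$ be the polynomial realizing $e_j(x)$. Apply (\ref{markov}) to the differences $P_{j+1}-P_j$, $j\ge i_0$. It follows that $\nabla P_j(x)$ converges at the rate $C2^{-\gamma j}$ to a uniformly bounded limit, and that $|\nabla^2P_j|\le C2^{j(1-\gamma)}$ on $Q(x,2^{-j})$. The limit is therefore $\nabla v(x)$, and
\begin{gather}
|\nabla P_j-\nabla v(x)|\le C2^{-\gamma j}\quad\mbox{on }Q(x,2^{-j}),\label{gr}\\
|v(y)-v(x)-\nabla v(x)(y-x)|\le C|y-x|^{1+\gamma}\quad\mbox{for }y\in Q(x,2^{-i_0}).\label{df}
\end{gather}

Put $\Psi(y)=(v'(y),y'')$ and $D_x=\nabla\Psi(x)$. The matrices $D_x^{\pm1}$ are bounded on $E$. By (\ref{df}) and Brouwer's theorem, there are $c,\varrho>0$ such that for all $x\in E$
$$c|y-x|\le|\Psi(y)-\Psi(x)|\le C|y-x|\quad\mbox{on }B(x,3\varrho),\qquad\Psi(B(x,\varrho))\supset B(\Psi(x),c\varrho).$$
For large $i_1$ we have $\diam E'\le\varrho$. Fix $x_0\in E'$. For each $\xi\in\Psi(B(x_0,2\varrho))$, choose any point $\Theta(\xi)\in B(x_0,2\varrho)$ with $\Psi(\Theta(\xi))=\xi$. Put $G=v''\circ\Theta$, so that
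$$v(\Theta(\xi))=(\xi',G(\xi)).$$
The mapping $\Psi$ is bi-Lipschitz on $E'$, and $\Theta$ is its inverse on $\Psi(E')$.

Let $x\in E'$ and $\xi_0=\Psi(x)$. Then $|\Theta(\xi)-x|\le|\xi-\xi_0|/c$. By (\ref{df}), $G$ is differentiable at $\xi_0$, with bounded gradient and with remainder $O(|\xi-\xi_0|^{1+\gamma})$. Since $\rank\nabla v(x)=m$, we have $\nabla''G(\xi_0)=0$.

Choose a constant integer $j_1$ such that $|\Theta(\xi)-x|\le2^{-j-2}$ for $\xi\in Q_j:=Q(\xi_0,2^{-j-j_1})$. For $j\ge i$ and $\xi\in Q_j$, consider the mapping
$$\Gamma(y)=y-D_x^{-1}\bigl((P_j'(y),y'')-\xi\bigr),$$
where $P_j=(P_j',P_j'')$ denotes the splitting into components. By (\ref{gr}), $\Gamma$ is $C2^{-\gamma j}$-Lipschitz on $Q(x,2^{-j})$. It moves the point $\Theta(\xi)$ by at most $Ct_j$. So, for large $i_1$, the iterates $y_0=x$, $y_{l+1}=\Gamma(y_l)$ stay within $2^{-j-2}$ of $\Theta(\xi)$. For $l=\lceil s/\gamma\rceil$ they satisfy
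$$|y_l-\Theta(\xi)|\le C2^{-j(1+\gamma l)}+Ct_j\le Ct_j .$$
The point $y_l$ is a polynomial in $\xi$ of bounded degree. Hence so is $\tilde P_j=P_j''(y_l)$, and
$$|G-\tilde P_j|\le Ct_j\qquad\mbox{on }Q_j .$$

Compare $\tilde P_j$ with the affine approximation of $G$ at $\xi_0$. By (\ref{markov}), $|\nabla\tilde P_j|\le C$ on $Q_j$, and $\nabla\tilde P_j(\xi_0)\to\nabla G(\xi_0)$. Applying (\ref{markov}) to consecutive differences gives
$$|\nabla''\tilde P_j(\xi_0)|\le C\sum_{l\ge j}2^lt_l\le C2^jt_j .$$
Thus, for large $i_1$, Theorem \ref{main} applies to $(\xi',G(\xi))$ on the set $\Psi(E')$, with error $Ct_j$ at the index $j+j_1$. This set is covered by a bounded number of cubes of side $2^{-i-j_1}$, and the theorem follows.
\end{proof}

\section{Proofs of the main results}

\subsection{Sufficiency in Theorem \ref{T3}}

Put $\Omega(t)=t^k\omega(t)$. If $m$ is decreased while $q$ and $\mu$ are kept fixed, then $s=1+\frac{n-\mu-q}{q-m}$ decreases, so (\ref{par}) and (\ref{crit}) remain true. It is therefore enough to treat the points of rank exactly $m$.

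Near such a point, after a permutation of coordinates, $\Psi(x)=(v'(x),x'')$ is a diffeomorphism. The class $C^{k,\omega}$ is locally preserved by composition and inversion. So $v\circ\Psi^{-1}(x)=(x',G(x))$ with $G\in C^{k,\omega}$, and the points of rank $m$ become the zeros of $\nabla''G$.

On a compact set of such zeros, the Taylor polynomials of $G$ satisfy (\ref{hyp}) for large $j$, with $t_j=C\Omega(2^{-j})$. Concavity of $\omega$ gives $2^{-k}\e_j\le\e_{j+1}\le\e_j$, and clearly $\e_j\to0$. Condition (\ref{crit}) says exactly that $\sum b_j=\infty$. Theorems \ref{main} and \ref{Fub} complete the proof. \qed

\subsection{Sufficiency in Theorem \ref{T4}}

Consider the points where $e_j(x)>2^{-j(1+\gamma)}$ for infinitely many $j$. By Lemma \ref{budget} and Chebyshev's inequality, they form a set of dimension less than $n$. By Lemma \ref{negl}, $Z_{v,m}$ is thus the union of a negligible set and countably many regular sets. Fix a regular set $E$.

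If $p=\infty$, apply Theorem \ref{sobcube} with $t_j=C2^{-js}L_j$. This sequence is admissible for large $j$, and $\sum b_j=\infty$ by (\ref{critp}). So $\Phi_v(E)=0$.

Now let $p<\infty$. Put
$$\ell_j=L_j^{-p/(sp-1)},\qquad\kappa=a/p\in(0,1).$$
Then $\ell_{j+1}/\ell_j\to1$, and (\ref{critp}) says that $\sum\ell_j=\infty$. Fix a small $\theta=\theta(s,\gamma)>0$. Then choose, in this order, a large number $T$, a large index $i$ and a small number $\lambda>0$. Define recursively
$$T_i=T,\qquad\beta_j=\min\{\lambda\ell_jT_j^\kappa,\ \theta T_j\},\qquad T_{j+1}=T_j-\beta_j .$$

We claim that $\beta_j=\theta T_j$ for all large $j$. Whenever $\beta_j=\lambda\ell_jT_j^\kappa$, we have
$$T_j^{1-\kappa}-T_{j+1}^{1-\kappa}\ge(1-\kappa)\lambda\ell_j.$$
Since $\sum\ell_j=\infty$, this cannot happen for all large $j$. So $\theta T_j^{1-\kappa}\le\lambda\ell_j$ for arbitrarily large $j$. This inequality passes from $j$ to $j+1$ as soon as $\ell_{j+1}/\ell_j\ge(1-\theta)^{1-\kappa}$, which proves the claim. In particular, $\beta_j$ decays exponentially, and $\sum_{l\ge j}\beta_l=T_j$.

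Since $i$ is large, we have $(1-\theta)^2\le\beta_{j+1}/\beta_j\le1+\theta$ and $\beta_j^s\le T^s\le2^j$ for $j\ge i$. Hence, for small $\theta$, the sequence
$$t_j=\min\{2^{-js}\beta_j^{-s},\ 2^{-j(1+\gamma)}\},\qquad j\ge i,$$
is admissible. It satisfies $b_j\ge\beta_j$.

Call a dyadic cube $Q$ of side $2^{-j}$, $j\ge i$, {\it bad} if $e(Q)>2^{-js}\beta_j^{-s}$. By Lemma \ref{budget}, the bad cubes of this size have total volume at most
\begin{equation}\label{badvol}
CL_j^p\beta_j^{sp}=C\beta_j(\beta_j/\ell_j)^{sp-1}\le C\lambda^{sp-1}\beta_jT_j^{sa-\kappa}.
\end{equation}
The left side decays exponentially in $j$. So the set $X$ of points that lie in infinitely many bad cubes has dimension less than $n$.

A point of $E\setminus X$ either lies in no bad cube or lies in a smallest one. By Theorem \ref{sobcube}, the points of the first kind contribute at most $CT^{-sa}$ to $\Phi_v$. By the same theorem, the points whose smallest bad cube is a given cube $Q$ of side $2^{-j}$ contribute at most $C|Q|T_{j+1}^{-sa}\le C|Q|T_j^{-sa}$. With (\ref{badvol}), we get
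$$\Phi_v(E\setminus X)\le CT^{-sa}+C\lambda^{sp-1}\sum_{j\ge i}\beta_jT_j^{-\kappa}\le CT^{-sa}+C\lambda^{sp-1}\int_0^T\frac{du}{u^\kappa}.$$
Here $C$ does not depend on $T$, $i$ or $\lambda$. So the right side can be made arbitrarily small.

It follows that there are countably many sets $X_l$ of dimension less than $n$ with $\Phi_v(E\setminus\bigcup X_l)=0$. By Theorem \ref{Fub} and Lemma \ref{negl}, $E$ is negligible. \qed

\subsection{Necessity in Theorems \ref{T3} and \ref{T4}}\label{nec}

Suppose that the relevant integral converges. In the smooth case put $\Omega(t)=t^k\omega(t)$ and $\psi=\Omega^{1/s}$. In the Sobolev case put $\Omega(t)=t^sL(t)$, and let $\psi$ be equivalent at $0$ to $tL(t)^{1/(s-1/p)}$, with $\psi(1)=1$. In both cases we may take $\psi$ to be an increasing homeomorphism of $[0,\infty)$, and $\int_0^1dt/\psi(t)<\infty$.

Define $\delta_j$ by $\psi(\delta_j)=2^{-j}$ for $j\ge1$. Then
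$$\sum_j2^j\delta_j\le2\sum_j2^j(\delta_j-\delta_{j+1})\le2\int_0^{\delta_1}\frac{dt}{\psi(t)}<\infty .$$

{\it The Cantor set.}
Put $\lambda_j=2^{-j}\bigl(1+\sum_{l>j}2^{l-1}\delta_l\bigr)$, so that $\lambda_{j-1}=2\lambda_j+\delta_j$. Start from $[0,\lambda_0]$, and at step $j$ remove from each remaining interval its middle open interval of length $\delta_j$. This produces a Cantor set $\mathcal C$ of measure one.

Put $\nu=n-m$ and $\K=\mathcal C^\nu$. The cubes of generation $j$ have side $\lambda_j\in[2^{-j},C2^{-j}]$ and are at least $\delta_j$ apart. We code the points of $\K$ by binary sequences, in which the $j$-th block of $\nu$ digits selects the cube of generation $j$.

{\it The mapping on $\K$.}
Since $sa\le\nu$ and $a\le d-m$, there are sets $\mathcal P,\mathcal P'\subset\N$ such that for all $l$
$$\#(\mathcal P\cap[1,l])=\lfloor lsa/\nu\rfloor,\qquad\#(\mathcal P'\cap[1,l])=\lfloor la/(d-m)\rfloor .$$
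Given $x\in\K$, copy its digits at the positions $\mathcal P$, in order, to the positions $\mathcal P'$ of a new sequence. Fill the other positions with zeros. Read the $j$-th block of $d-m$ digits of the new sequence as the $j$-th binary digits of a point $g(x)\in[0,1]^{d-m}$.

The first $j$ blocks of $x$ determine the first $\lfloor js\rfloor$ blocks of $g(x)$. Hence
\begin{equation}\label{osc}
\diam g(\K\cap Q)\le C2^{-js}\qquad\mbox{for each cube $Q$ of generation }j .
\end{equation}

The uniform distribution of the copied digits gives a measure on $g(\K)$ for which balls of radius $r$ have mass at most $Cr^a$. Likewise, the uniform distribution of the other digits gives a measure on each nonempty fibre of $g$ for which such balls have mass at most $Cr^\mu$. By the mass distribution principle,
$$\Ha^q\bigl([0,1]^m\times g(\K)\bigr)>0,\qquad\Ha^\mu(g^{-1}(y))>0\quad\mbox{for all }y\in g(\K).$$
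Suppose that $g$ is extended to a $C^1$ mapping with $\nabla g=0$ on $\K$, and that $v(x)=(x',g(x''))$ near $[0,1]^m\times\K$. Then $Z_{v,m}$ contains this set, so it is not negligible. It remains to find such an extension in the required class.

{\it The smooth case.}
If $x,y\in\K$ are first separated at generation $j$, then (\ref{osc}) gives
\begin{equation}\label{whit}
|g(x)-g(y)|\le C2^{-js}=C\Omega(\delta_j)\le C\Omega(|x-y|).
\end{equation}
By the Whitney--Glaeser extension theorem \cite{Gl}, $g$ extends to a compactly supported $C^{k,\omega}$ mapping whose derivatives of orders $1,\dots,k$ vanish on $\K$. Take $v(x)=(x',g(x''))$.

{\it The Sobolev case.}
Here $\delta_{j+1}/\delta_j\to1/2$, so $\delta_j=2^{-j+o(j)}$. For each cube $Q$ of generation $j\ge1$, choose a smooth function $\phi_Q$ with $|\nabla^l\phi_Q|\le C_l\delta_j^{-l}$ that equals $1$ near $Q$ and vanishes outside the $\delta_j/3$-neighbourhood of $Q$. Choose a point $x_Q\in\K\cap Q$ in every cube, and let $\hat Q$ be the parent of $Q$. Put
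$$g_j=\sum_{Q\text{ of generation }j}\bigl(g(x_Q)-g(x_{\hat Q})\bigr)\phi_Q .$$
Let $g_0$ be smooth, compactly supported, and equal to $g(x_{Q_0})$ near the initial cube $Q_0$.

By (\ref{osc}), $|g_j|\le C2^{-js}$ and $|\nabla g_j|\le C2^{-js}/\delta_j$. Since $s>1$, the series $\sum g_j$ converges in $C^1$. Its sum extends $g$, and its gradient vanishes on $\K$.

The support of $\nabla g_j$ has measure at most $C2^j\delta_j$. So for $1\le l\le N$,
$$\|\nabla^lg_j\|_{L_p}\le C2^{-js}(2^j\delta_j)^{1/p}\delta_j^{-l}=C\psi(\delta_j)^{s-1/p}\delta_j^{1/p-l}\le C\Omega(\delta_j)\delta_j^{-l}.$$
Let $\chi\in C^\infty_c(\R^n)$ equal $1$ near $[0,1]^m\times\K$. The same bounds hold for $\chi(x)g_j(x'')$, because $2^{-js}\le C\Omega(\delta_j)/\delta_j$. Put $v(x)=\chi(x)(x',g(x''))$. Since $1<s<N$, for $|h|\le1$ we get
$$\|\Delta_h^Nv\|_{L_p}\le C|h|^N+C\sum_j\Omega(\delta_j)\min\Bigl\{\frac{|h|}{\delta_j},\Bigl(\frac{|h|}{\delta_j}\Bigr)^N\Bigr\}\le C\Omega(|h|).$$
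Thus $v\in H^{s,L}_p$. \qed

\subsection{Proofs of Corollaries \ref{C1} and \ref{C2}}

\begin{proof}[Proof of Corollary \ref{C1}]
Take $m=\mu=0$, $q=d=1$, $s=n$ and $k=n-1$. If the integral diverges, Theorem \ref{T1} shows that the image of a connected critical set is an interval of length zero.

Suppose that it converges, and let $\K\subset\R^n$ be the set from Subsection \ref{nec}. Its cubes correspond naturally to the dyadic subcubes of $[0,1]^n$. Order them as in the construction of the Hilbert curve. These orders are compatible between generations, and consecutive dyadic cubes share a face.

Define $f:\K\to[0,1]$ by sending the $l$-th cube of generation $j$ into $[(l-1)2^{-nj},l2^{-nj}]$. Then $f$ satisfies (\ref{whit}), and it carries Lebesgue measure on $\K$ to Lebesgue measure on $[0,1]$.

Consider two consecutive cubes. By the face condition, the last point of $\K$ in the first cube and the first point of $\K$ in the second differ in one coordinate only. In that coordinate they are the two ends of a gap of $\mathcal C$. The function $f$ takes the same value at both points. Join them by a segment, and extend $f$ to it as a constant. The lengths of these segments tend to zero. Together with $\K$ they form an arc $\Gamma$, along which $f$ is nondecreasing from $0$ to $1$.

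We check that (\ref{whit}) persists on $\Gamma$. Let $x,y\in\Gamma$. If they lie on segments that cross the same gap in the same coordinate, move both to the same end of that gap. Otherwise move each of them, if it is not in $\K$, to the nearer end of its segment; this moves it by at most $|x-y|$. In both cases we obtain points of $\K$ with the same values of $f$, at distance at most $3|x-y|$. So $|f(x)-f(y)|\le C\Omega(|x-y|)$ on $\Gamma$.

By \cite{Gl}, $f$ extends to a compactly supported $C^{n-1,\omega}$ function with $\nabla f=0$ on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The fields in (i) are exactly the fields $b=\nabla^\perp f$ with compactly supported $f\in C^{1,\omega}(\R^2)$. Let $E^*$ be the union of all connected components of positive length of the level sets of $f$. The main theorem of \cite{ABC} states that uniqueness of bounded solutions holds for $b$ if and only if the image under $f$ of Lebesgue measure on $\{\nabla f=0\}\cap E^*$ is a singular measure. Under (ii) this is the case, because the critical values form a null set by Theorem \ref{T1}.

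If (ii) fails, take the function $f$ and the arc $\Gamma$ from the previous proof, with $n=2$. Let $x\in\K$ be such that $y=f(x)$ is not a dyadic rational. Then $f<y$ on $\Gamma$ before $x$, and $f>y$ on $\Gamma$ after $x$. So every small Jordan curve around $x$ meets the compact set $f^{-1}(y)$.

By Zoretti's theorem, a one-point component of a planar compact set is enclosed by arbitrarily small Jordan curves that avoid the set. Hence $x\in E^*$. Thus $\{\nabla f=0\}\cap E^*$ contains all but countably many points of $\K$. The image measure therefore dominates Lebesgue measure on $[0,1]$, and uniqueness fails.
\end{proof}

\end{document}
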